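# The Set Of Convergence Of The Periodic Goodwillie Tower

Claude

*Autonomous unpublished manuscript*

# Chapter 1. Introduction

The Goodwillie tower $\{P_nX\}$ of the identity functor resolves a space into infinite loop spaces, and it computes $X$ only if it converges there. The thesis of Mauer-Oats [MO] starts from the expectation that the true set of convergence is the class of nilpotent spaces. It also supplies a reason: in [MO, §10.2] the tower of the loop group appears as a derived form of the lower central series. For a simply connected space this reason stays hidden, because connectivity alone forces convergence.

Connectivity is of no help in $v_h$-periodic homotopy, where the tower has its best known application. Arone and Mahowald [AM] proved that the periodic tower converges on spheres. Behrens and Rezk [BR, §8] proved a $K(h)$-local fibration theorem and added $SU(k)$ and $Sp(k)$. Brantner and Heuts [BH] showed that the tower diverges on wedges of spheres and, for $h=1$, on odd primary Moore spaces. Further examples appear in [He] and [BT]. The problem of characterizing the spaces on which the periodic tower converges is posed by Arone and Ching [AC2] and by Heuts [He, §2].

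We solve this problem for finite complexes when the prime is large compared with the dimension. Let $X$ be a simply connected finite complex of dimension $d$, let $p>2d^{d+1}$, and let $h\ge1$. Our main result, Theorem 6.1, says that

> *the $v_h$-periodic Goodwillie tower converges at $X$ if and only if the Lie algebra of primitives in $H_*(\Omega X;\mathbb F_p)$ is nilpotent.*

An equivalent condition is that the mod $p$ Betti numbers of $\Omega X$ grow polynomially. The answer is the same at every height, and the same for the telescopic and the $K(h)$-local towers. For a fixed $X$ and all but finitely many primes, the tower therefore converges exactly when $X$ is rationally elliptic.

Divergence comes from commutators. Long commutators vanish in each $\Omega P_nX$, so a countability argument forces them to vanish in the periodic homotopy of $X$ whenever the tower converges. To detect them we show that ordinary homology classes of $\Omega X$ survive to Morava $K$-theory. This is not a matter of sparseness, since $\Omega X$ has cells in all dimensions. It holds because local systems on $X$ involve only a bounded amount of coherence. Convergence comes from removing odd spheres from $X$ one at a time, together with a fibration theorem for the limit of the tower.

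We do not obtain a characterization at small primes, and we have not tried to optimize the bound on $p$. For $h=1$ we do show that convergence at any one prime forces $X$ to be rationally elliptic (Theorem 7.3).

Chapter 2 collects the results we quote. Chapter 3 studies the limit of the periodic tower. Chapter 4 computes the Morava $K$-theory of $\Omega X$, and Chapter 5 contains three lemmas on loop space homology. We prove the main theorem in Chapter 6. Chapter 7 gives its consequences and treats height one.

# Chapter 2. Periodic Homotopy And Loop Spaces

## 2.1 Spaces And Spectra

We fix a prime $p$ and write $k=\mathbb F_p$. Homology has coefficients in $k$ unless others are shown. Spaces are pointed and spectra are $p$-local. We write $M^n(p^r)$ for the Moore space $S^{n-1}\cup_{p^r}e^n$.

A *finite $p$-local space* is the localization of a simply connected finite complex, and its *dimension* is the top degree of its homology. A simply connected $p$-local space of finite type with no homology above degree $e$ is the localization of a finite complex of dimension at most $e$.

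## 2.2 Telescopic Functors

Fix $h\ge1$ and a finite complex $V$ of type $h$ with a $v_h$ self-map $v$. We choose $V$ so that there is a map $V\to S^t$ that is onto in $K(h)_*$. A high suspension of $V_0\wedge DV_0$, with $V_0$ of type $h$, will do.

The telescopic functor $\Phi_v$ from spaces to spectra has $\pi_*\Phi_vX=v^{-1}\pi_*(X;V)$. We treat two cases together:
$$(\Phi,L)=(\Phi_v,\,L_{T(h)})\qquad\text{or}\qquad(\Phi,L)=(L_{K(h)}\Phi_v,\,L_{K(h)}).$$
The following properties are standard for $\Phi_v$; see [K2, §§3–4]. They pass to the second case because $L_{K(h)}\Phi_v\simeq L_hS\wedge\Phi_v$.

1. $\Phi$ preserves homotopy pullbacks and filtered homotopy colimits. Hence $P_n\Phi\simeq\Phi P_n$, and $\Phi\operatorname{Map}(Z,X)\simeq\operatorname{Map}(Z,\Phi X)$ for finite $Z$.
2. $\pi_*\Phi X$ is periodic, naturally in $X$.
3. $\Phi\Omega^\infty E\simeq\operatorname{Map}(V,LE)$, and this functor of $E$ preserves homotopy colimits.
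4. If $X$ has countable homotopy groups, so does $\Phi X$.

**Definition 2.1.** Put $\Phi_\infty X=\operatorname{holim}_n\Phi P_nX$. The *periodic tower converges at $X$* if $\Phi X\to\Phi_\infty X$ is an equivalence.

This does not depend on $V$. Such spaces are also called $\Phi$-good [He] or $\Phi_{K(h)}$-good [BR]. For simply connected spaces and for $S^1$, neither $\Phi$ nor $\Phi_\infty$ is changed by localization at $p$.

**Theorem 2.2** ([AM]; see also [BH]). *The periodic tower of every sphere $S^n$, $n\ge1$, is eventually constant and converges.*

Let $\partial_n$ be the $n^{\text{th}}$ derivative of the identity. The norm map is an equivalence for finite groups acting on $T(h)$-local spectra, with orbits formed $T(h)$-locally [K1]. So by (3), the $n^{\text{th}}$ layer of the periodic tower is
$$\Phi D_nX\simeq\operatorname{Map}\big(V,L(\partial_n\wedge X^{\wedge n})\big)_{h\Sigma_n}\simeq\operatorname{Map}\big(V,L(\partial_n\wedge X^{\wedge n})\big)^{h\Sigma_n}.\tag{2.3}$$

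## 2.3 Loop Space Homology

**Theorem 2.4** (Anick [An], Halperin [Ha]). *Let $p$ be odd and let $Y$ be a finite $p$-local space of dimension at most $p$. Then $C^*(Y;k)$ is weakly equivalent, as a differential algebra, to a minimal Sullivan algebra $(\Lambda W,d)$ with $W=W^{\ge2}$. There is a graded Lie algebra $\mathfrak g$, with $\mathfrak g_{n-1}$ dual to $W^n$, such that $H_*\Omega Y\cong U\mathfrak g$ as Hopf algebras.*

We call the members of a basis of $W$ the *generators* of $Y$. By the Poincaré–Birkhoff–Witt theorem, the Poincaré series of $\Omega Y$ has one factor for each generator. For a generator of degree $n$ this factor is $1+z^{n-1}$ if $n$ is even and $(1-z^{n-1})^{-1}$ if $n$ is odd. So the series determines the number of generators in each degree.

The *depth* of a connected graded algebra $H$ is the least $s$ with $\operatorname{Ext}^s_H(k,H)\ne0$.

**Theorem 2.5** ([FHLT]). *If $X$ is a simply connected finite complex of dimension $d$, then $\operatorname{depth}H_*\Omega X\le\operatorname{cat}X\le d/2$.*

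**Definition 2.6.** A primitive $x\in H_*\Omega X$ is *Engel* if for each primitive $y$ we have $\operatorname{ad}(x)^jy=0$ for large $j$. It is a *Hurewicz class* if it is the image of the top class under some map $M^n(p)\to\Omega X$, $n\ge2$.

When Theorem 2.4 applies, $H_*\Omega X$ is primitively generated. An Engel element of even degree then acts locally nilpotently on the whole algebra.

# Chapter 3. Properties Of $\Phi_\infty$

The first two sections of this chapter are used to prove divergence, and the last two to prove convergence.

## 3.1 A Convergent Tower Detects At A Finite Stage

Cardinality was used as an obstruction to convergence in [BH]. We need it in the following form.

**Lemma 3.1.** *Suppose $A\simeq\operatorname{holim}A_n$, where $A$ and the $A_n$ are spaces or spectra with countable homotopy groups. For each $j$ (with $j\ge1$ for spaces), the map $\pi_jA\to\pi_jA_n$ is injective for large $n$.*

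*Proof.* The $\lim^1$ term in the Milnor sequence for $\pi_jA$ is countable. For a tower of countable abelian groups, $\lim^1$ is zero or uncountable [Gr], so this term vanishes. Hence $\pi_jA$ is the limit of its images in the groups $\pi_jA_n$. These images form a tower of surjections. If infinitely many of the surjections had a kernel, the limit would be uncountable. ∎

**Corollary 3.2.** *Let $X$ be a simply connected finite complex at which the periodic tower converges, and let $Z$ be a finite complex. There is an $n$ such that*
$$\pi_*\operatorname{Map}(Z,\Phi X)\to\pi_*\operatorname{Map}(Z,\Phi P_nX)$$
*is injective in all degrees.*

*Proof.* Lemma 3.1 applies by property (4). By property (2), only finitely many degrees need to be considered. ∎

**Example 3.3.** The lemma also confirms the expectation of [MO] for the integral tower of the identity on a connected countable complex $X$. The limit of that tower is $\mathbb Z_\infty X$ [AK], so it converges if $X$ is nilpotent. Conversely, $P_nX$ is a finite tower of principal fibrations with connected infinite loop spaces as fibers, so it is nilpotent. If the tower converges, each $\pi_jX$ embeds equivariantly in some $\pi_jP_nX$. Hence $X$ is nilpotent.

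## 3.2 Long Commutators Vanish In $\Omega P_nX$

The next lemma is known; compare [MO, §10.2] and [BD].

**Lemma 3.4.** *The iterated commutator map $(\Omega X)^{\wedge(n+1)}\to\Omega X$ becomes null in $\Omega P_nX$.*

*Proof.* Model $\Omega X$ by Kan's loop group, so that the commutator map is natural. Its source is the diagonal of a functor that is reduced in each of $n+1$ variables. Therefore $P_n$ of the source is contractible [Go, §3]. The composite to $P_n\Omega\simeq\Omega P_n$ factors through this contractible functor. ∎

## 3.3 $\Phi_\infty$ Preserves Products

**Lemma 3.5.** *The map $\Phi_\infty(X\times Y)\to\Phi_\infty X\times\Phi_\infty Y$ is an equivalence.*

*Proof.* The pair $(X,Y)$ is a retract of $(Z,Z)$ for $Z=X\vee Y$, so it is enough to treat $Z\times Z$. Let $G_n(Z)$ be the fiber of
$$P_n\Phi(Z\times Z)\to P_n\Phi(Z)\times P_n\Phi(Z).$$
The functor $\Sigma^\infty(Z\times Z)$ splits as $\Sigma^\infty(Z\vee Z\vee Z^{\wedge2})$. So (2.3) shows that $G_n$ is $2n$-excisive.

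For reduced functors $F$ and $G$, the map $P_n(FG)\to P_n((P_nF)G)$ is an equivalence [AC1, Proposition 3.1]. Take $F=\Phi$ and $G(Z)=Z\times Z$. Since $\Phi$ preserves products, we obtain $P_nG_n\simeq0$.

The map $G_{2n}\to G_n$ factors through $P_{2n}G_{2n}\simeq0$. Hence $\operatorname{holim}G_n\simeq0$. ∎

## 3.4 $\Phi_\infty$ Preserves Unipotent Fibrations

A *local system* on $B$ is a functor from the $\infty$-groupoid $B$ to spectra. We write $\pi^*$ for the constant local system functor and $\pi_!$ for its left adjoint, the homotopy colimit over $B$.

**Definition 3.6.** A local system is *unipotent* if it is obtained from constant ones by finitely many extensions. A fibration $Y\to E\to B$ is *unipotent* if the local system $b\mapsto\Sigma^\infty_+E_b$ is.

Behrens and Rezk prove a $K(h)$-local version of the next proposition for finite complexes, using topological André–Quillen cohomology [BR, §8]. The argument here covers the telescopic tower too.

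**Proposition 3.7.** *If $Y\to E\to B$ is a unipotent fibration, then $\Phi_\infty Y\to\Phi_\infty E\to\Phi_\infty B$ is a fibration sequence. So if the periodic tower converges at two of the three spaces, it converges at the third.*

*Proof.* Let $C^s=E\times B^s$ be the Eilenberg–Moore cosimplicial space, coaugmented by $Y$. We first claim that
$$F\Sigma^\infty_+Y\simeq\operatorname{Tot}F\Sigma_+^\infty C^\bullet$$
for every exact functor $F$ on spectra.

The space $C^\bullet$ is pulled back along $E\to B$ from $B\times B^\bullet$. So $\Sigma^\infty_+C^\bullet$, with its coaugmentation, is the value of an exact functor on the local system $b\mapsto\Sigma^\infty_+E_b$. On a constant local system $\pi^*N$ this functor gives $N\wedge(B\times B^\bullet)_+$, which has an extra codegeneracy. The claim follows by induction over the extensions.

The fibration $Y^n\to E^n\to B^n$ is also unipotent, and $\Sigma^\infty Y^{\wedge n}$ is a natural retract of $\Sigma^\infty_+Y^n$. So the functor $\operatorname{Map}(V,L(\partial_n\wedge(-)^{\wedge n}))$ takes $Y\to C^\bullet$ to a limit diagram. Homotopy fixed points commute with limits, so by (2.3) the same holds for $\Phi D_n$. It then holds for each $\Phi P_n$ by induction, and hence for $\Phi_\infty$.

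By Lemma 3.5, $\Phi_\infty C^\bullet$ is the cosimplicial spectrum $\Phi_\infty E\times(\Phi_\infty B)^\bullet$. Its totalization is the fiber of $\Phi_\infty E\to\Phi_\infty B$. The last statement follows because $\Phi$ preserves fibration sequences. ∎

**Lemma 3.8.** *Let $B$ be a finite $p$-local space of dimension $e$. Let $N$ be a local system on $B$ whose stalks are finite spectra with homology in degrees $0$ through $e'$. If $e+e'<2p-3$, then $N$ is unipotent.*

*Proof.* Let $A$ be the lowest nonzero integral homology group of the stalk, in degree $m$. Since $B$ is simply connected, $A$ is also the lowest homology group of $\pi_!N$.

The spectrum $\pi_!N$ has dimension at most $e+e'$. The Moore spectrum $SA$ has no homotopy strictly between degrees $0$ and $2p-3$. So the fundamental class of $\pi_!N$ lifts to a map $\pi_!N\to\Sigma^mSA$.

The fiber of the adjoint map $N\to\pi^*\Sigma^mSA$ has stalks with homology in degrees $m+1$ through $e'$. Repeating the construction exhausts $N$. ∎

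# Chapter 4. The Morava $K$-Theory Of $\Omega X$

Throughout this chapter, $X$ is a simply connected finite complex of dimension $d$.

## 4.1 Finite Approximations To $\Sigma^\infty_+\Omega X$

We build the Goodwillie tower of $\Sigma^\infty_+\Omega$ at $X$ from local systems. For a local system $N$ on $X$, put
$$\Psi N=\operatorname{hofib}(N\to\pi^*\pi_!N).$$
Let $\mathcal F$ be the value on the sphere spectrum of the left adjoint to the stalk functor. Its stalk is $\Sigma^\infty_+\Omega X$, and $\pi_!\mathcal F\simeq S$. Let $Q_n$ be the stalk of the cofiber of $\Psi^n\mathcal F\to\mathcal F$.

**Lemma 4.1.** *The spectrum $Q_n$ is finite, and $\Sigma^\infty_+\Omega X\to Q_n$ is an isomorphism on homology in degrees below $n$, with any coefficients.*

*Proof.* We have $\pi_!\pi^*\pi_!N\simeq X_+\wedge\pi_!N$, and so $\pi_!\Psi N\simeq\Sigma^{-1}X\wedge\pi_!N$. The cofiber of $\Psi^{j+1}\mathcal F\to\Psi^j\mathcal F$ is therefore constant with value $(\Sigma^{-1}X)^{\wedge j}$. This proves finiteness.

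Suppose the stalk of $N$ is $(m-1)$-connected. Since $X$ is simply connected, the map from the stalk to $\pi_!N$ is an isomorphism on $\pi_m$ and onto on $\pi_{m+1}$. So $\Psi$ raises connectivity by one, and the stalk of $\Psi^n\mathcal F$ is $(n-1)$-connected. ∎

## 4.2 The Atiyah–Hirzebruch Spectral Sequence Collapses

For an $\infty$-category $\mathcal C$, let $\mathrm h_N\mathcal C$ be its homotopy $N$-category. It is formed by discarding the homotopy groups of mapping spaces in degrees $N$ and above.

Give $K(h)$ an $A_\infty$ structure. Let $R$ be the generalized Eilenberg–MacLane ring spectrum with $R_*=k[v_h^{\pm1}]$, so that $R_*E=H_*E\otimes R_*$. We use the following case of Franke's algebraicity conjecture. It applies because $K(h)_*$ is a graded field concentrated in degrees divisible by $2p^h-2$.

**Theorem 4.2** (Patchkoria–Pstrągowski [PP]). *For $1\le N<2p^h-2$ there is an equivalence $\mathrm h_N\operatorname{Mod}_{K(h)}\simeq\mathrm h_N\operatorname{Mod}_R$.*

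**Proposition 4.3.** *If $2p^h\ge d+5$, the Atiyah–Hirzebruch spectral sequence for $K(h)_*\Omega X$ has no nonzero differentials.*

*Proof.* Put $N=d+2$ and consider $\operatorname{Fun}(X,\mathcal C)\to\operatorname{Fun}(X,\mathrm h_N\mathcal C)$. Objects are maps out of a $d$-dimensional complex, and mapping spaces are spaces of sections over it. Obstruction theory shows that this functor is essentially surjective, and that it is bijective on $\pi_0$ and $\pi_1$ of mapping spaces. So Theorem 4.2 gives an equivalence
$$\mathrm h_2\operatorname{Fun}(X,\operatorname{Mod}_{K(h)})\simeq\mathrm h_2\operatorname{Fun}(X,\operatorname{Mod}_R).$$
It commutes with $\pi^*$ and with the stalk functor. On homotopy categories it therefore commutes with their left adjoints.

It also preserves the fiber of a map $A\to B$, together with the map from the fiber to $A$. Indeed, the fiber represents the functor
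$$T\mapsto\pi_0\operatorname{hofib}\big(\operatorname{Map}(T,A)\to\operatorname{Map}(T,B)\big),$$
which depends only on the fundamental groupoids of the mapping spaces.

Both module categories have semisimple homotopy categories, so the equivalence preserves ranks. In particular it takes $K(h)$ to a suspension of $R$. Up to that suspension, it takes $K(h)\wedge\mathcal F$ to $R\wedge\mathcal F$. By induction on $j$, it matches the maps $\Psi^{j+1}\mathcal F\to\Psi^j\mathcal F$ smashed with the two rings. Passing to the fiber of the composite and then to stalks gives
$$\dim_{K(h)_*}K(h)_*Q_n=\dim_kH_*Q_n.$$

These dimensions are finite, so the spectral sequence for $Q_n$ has no differentials. Differentials lower homological degree. By Lemma 4.1 and naturality, they vanish on $H_j\Omega X$ for $j<n$, and $n$ is arbitrary. ∎

# Chapter 5. Technical Lemmas

In this chapter $p\ge5$. Each lemma is a mod $p$ form of a fact from rational homotopy theory.

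## 5.1 Low Degree Primitives Are Hurewicz Classes

**Lemma 5.1.** *If $X$ is simply connected of finite type and $2\le n<p$, every primitive in $H_n\Omega X$ is a Hurewicz class.*

*Proof.* Localize at $p$. Let $G_j$ be the $(j-1)$-connected cover of $\Omega X$, and let $K_j=K(A,j)$ with $A=\pi_j\Omega X$.

By Cartan's computation, in degrees below $2p-2$ the algebra $H_*K_j$ is free graded commutative on $A/p$ in degree $j$ and $\operatorname{Tor}(A,k)$ in degree $j+1$. These generators span the primitives in that range. They are carried by maps from $S^j$ and $M^{j+1}(p)$, and such maps lift to $G_j$.

Hence $H_*G_j\to H_*K_j$ is onto in this range. The Serre spectral sequence then shows that $H_*G_{j+1}\to H_*G_j\to H_*K_j$ is a short exact sequence of Hopf algebras through degree $n$. Taking primitives is left exact. So a primitive in $H_nG_j$ is the sum of a Hurewicz class and a primitive from $G_{j+1}$.

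Since $H_nG_{n+1}=0$, every primitive in $H_n\Omega X$ is a sum of Hurewicz classes. The top class of $M^n(p)$ is primitive, so the pointwise product of maps realizes this sum. ∎

## 5.2 Engel Elements Lower The Depth

The next argument is that of Félix, Halperin, Jacobsson, Löfwall and Thomas [FHJLT]. We include it to show that it does not depend on the characteristic. Write $\operatorname{depth}\mathfrak g$ for the depth of $U\mathfrak g$.

**Lemma 5.2.** *Let $\mathfrak g$ be a positively graded Lie algebra of finite type, and let $\mathfrak j$ be an ideal.*

1. *We have $\operatorname{depth}\mathfrak j\le\operatorname{depth}\mathfrak g$.*
2. *If $\mathfrak g=kx\oplus\mathfrak j$, with $x$ of even degree and $\operatorname{ad}x$ locally nilpotent, then $\operatorname{depth}\mathfrak j+1\le\operatorname{depth}\mathfrak g$.*
3. *If $\operatorname{ad}x$ is locally nilpotent for every $x$ of even degree less than $B$, then these elements span a space of dimension at most $\operatorname{depth}\mathfrak g$.*

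*Proof.* Let $M=(U\mathfrak g)^\sharp$ be the graded dual. The depth of $\mathfrak g$ is the least $s$ for which $H_s(\mathfrak g;M)=\operatorname{Tor}_s^{U\mathfrak g}(k,M)$ is nonzero. As a $\mathfrak j$-module, $M$ is a sum of shifts of $(U\mathfrak j)^\sharp$. So $H_s(\mathfrak j;M)=0$ for $s<\operatorname{depth}\mathfrak j$, and the Hochschild–Serre spectral sequence gives (1).

For (2), write $U\mathfrak g=k[x]\otimes U\mathfrak j$. Then
$$H_s(\mathfrak j;M)=k[x]^\sharp\otimes H_s(\mathfrak j;(U\mathfrak j)^\sharp),$$
and $x$ acts on this as $\delta+\theta$. Here $\delta$ is dual to multiplication by $x$ on the first factor, and $\theta$ is induced by $\operatorname{ad}x$ on the second.

The operator $\theta$ is locally nilpotent on the bar complex. This holds on $U\mathfrak j$ by hypothesis, and on $(U\mathfrak j)^\sharp$ for degree reasons. Let $\sigma$ be a right inverse of $\delta$ on the first factor. Then $\delta+\theta=\delta(1+\sigma\theta)$, and $1+\sigma\theta$ is invertible. So $x$ acts surjectively. The spectral sequence now embeds $H_s(\mathfrak g;M)$ in $H_{s-1}(\mathfrak j;M)$, which proves (2).

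For (3), remove basis elements of $\mathfrak g$ one at a time, lowest degree first. Each remaining span is an ideal in the previous one, so (1) and (2) apply. ∎

## 5.3 Even Generators Require Odd Generators

The use of Krull's height theorem here follows Friedlander and Halperin [FH].

**Lemma 5.3.** *Let $Y$ be a finite $p$-local space of dimension $e\le p$. Suppose that $u_1,\dots,u_r$ are distinct generators of even degree that are cocycles. Then each has degree at most $e$, and $Y$ has at least $r$ odd generators of degree less than $2e$.*

*Proof.* By minimality $u_i$ is not a coboundary, so $|u_i|\le e$. Some power of $u_i$ has degree in the interval $(e,2e]$, and this power is a coboundary.

Let $\phi:\Lambda W\to k[u_1,\dots,u_r]$ kill all other generators. It vanishes in odd degrees. By the Leibniz rule, it takes every coboundary of degree at most $2e$ into the ideal $J$ generated by the elements $\phi(dy)$, with $y$ an odd generator of degree less than $2e$.

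So $J$ is a proper ideal containing a power of each $u_i$. It has height $r$, and hence needs at least $r$ generators. ∎

# Chapter 6. The Main Theorem

## 6.1 Statement And Outline

**Theorem 6.1.** *Let $X$ be a simply connected finite complex of dimension $d\ge2$, and let $p>2d^{d+1}$. The following are equivalent.*

- *(a) For some $h\ge1$, the telescopic or the $K(h)$-local periodic tower converges at $X$.*
- *(b) For every $h\ge1$, both towers converge at $X$.*
- *(c) The Lie algebra of primitives in $H_*(\Omega X;\mathbb F_p)$ is nilpotent.*
- *(d) The numbers $\dim H_n(\Omega X;\mathbb F_p)$ are bounded by a polynomial in $n$.*
- *(e) There are finite $p$-local spaces $X_{(p)}=X_0,X_1,\dots,X_s\simeq\ast$ such that each $X_{i+1}$ is either the fiber of a map from $X_i$ to an odd $p$-local sphere, or the total space of a fibration over $X_i$ with such a sphere as fiber.*

The algebraic equivalence of nilpotence and polynomial growth goes back to [FHT1]. Put $D=d^{d+1}$ and $c=\lfloor d/2\rfloor$, so that $2D<p$. The proof turns on one condition.

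**Hypothesis 6.2.** Every primitive of $H_*\Omega X$ of even degree less than $2D$ is Engel.

In Section 6.2 we show that every periodic tower diverges when the hypothesis fails. In Section 6.3 we show that when it holds, there is a sequence as in (e) with all dimensions at most $D$. The fibrations in that sequence are unipotent, and so every tower converges.

## 6.2 Case: Some Primitive Is Not Engel

**Proposition 6.3.** *Let $X$ be a simply connected finite complex of dimension $d$. Suppose that $p$ is odd and $2p^h\ge d+5$. If the periodic tower converges at $X$, then every Hurewicz class is Engel.*

*Proof.* Let $x$ be the image of the top class $\nu$ under a map $M^m(p)\to\Omega X$. Suppose that $y\in H_r\Omega X$ is primitive and that $\operatorname{ad}(x)^jy\ne0$ for all $j$. Let $Z$ be a finite $(r+1)$-skeleton of $\Omega X$.

Since $p$ is odd, $M^a(p)\wedge M^b(p)\simeq M^{a+b}(p)\vee M^{a+b-1}(p)$. So there is a map $M^{mj}(p)\to M^m(p)^{\wedge j}$ taking top class to top class. Composing with the iterated commutator gives
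$$g_j:M^{mj}(p)\wedge Z\to(\Omega X)^{\wedge(j+1)}\to\Omega X.$$
On primitives the commutator map induces the Lie bracket. Hence $(g_j)_*(\nu\otimes y)=\pm\operatorname{ad}(x)^jy\ne0$.

By Proposition 4.3, $y$ is a permanent cycle in the Atiyah–Hirzebruch spectral sequence for $K(h)_*Z$, because $Z$ and $\Omega X$ have the same homology through degree $r$. So $\nu\otimes y$ is a permanent cycle. By the same proposition, its image is not a boundary. Therefore $K(h)_*g_j\ne0$.

Put $Z'=M^2(p)\wedge Z$, which does not depend on $j$. For large $j$, compose $g_j$ with the map $V\to S^t$ to get
$$g_j':\Sigma^{mj-2-t}V\wedge Z'\to\Omega X.$$
This map is still nonzero on $K(h)_*$. It defines a class $\gamma_j\in\pi_*\operatorname{Map}(Z',\Phi\Omega X)$. The map $\Omega X\to\Omega^\infty\Sigma^\infty\Omega X$ takes $\gamma_j$ to the stable class of $g_j'$ in
$$\pi_*\operatorname{Map}(V\wedge Z',L\Sigma^\infty\Omega X),$$
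and that class is detected by $K(h)_*$. So $\gamma_j\ne0$.

By Lemma 3.4, $\gamma_j$ vanishes in $\Omega P_nX$ whenever $j\ge n$. This contradicts Corollary 3.2. ∎

## 6.3 Case: All Low Degree Even Primitives Are Engel

In this section $X$ and $p$ are as in Theorem 6.1, Hypothesis 6.2 holds, and all spaces are localized at $p$. The idea of removing one sphere at a time comes from McGibbon and Wilkerson [MW]. Here we must allow torsion, and we must bound the dimensions that occur.

**Lemma 6.4.** *Let $Y$ be a noncontractible finite $p$-local space of dimension $e\le D$, with a map to $X$ that is injective on loop space homology. Let $m$ be the lowest degree of a generator of $Y$. Then there are an integer $n\in\{m,m+1\}$ with $n\le e$, a finite $p$-local space $Y'$, and a map $Y'\to Y$ with the following properties.*

1. *If $n$ is odd, $Y'$ is the fiber of a map $Y\to S^n$, and $\dim Y'\le e$.*
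2. *If $n$ is even, $Y'\to Y$ has fiber $S^{n-1}$, and $\dim Y'\le e+n-1$.*
3. *The map $H_*\Omega Y'\to H_*\Omega Y$ is injective. The space $Y'$ has one generator fewer than $Y$ in degree $n$, and the same number in all other degrees.*

*Proof.* Choose a nonzero cyclic summand of $\pi_mY\cong H_m(Y;\mathbb Z_{(p)})$. If it is $\mathbb Z_{(p)}$, put $n=m$ and $M=S^{m-1}$. If it is $\mathbb Z/p^r$, put $n=m+1$ and $M=M^m(p^r)$. The summand is realized by a map $\Sigma M\to Y$.

There is a class $u\in H^n(Y;\mathbb Z_{(p)})$ that restricts to the dual of the top cell of $\Sigma M$. In the first case it is the projection to the summand. In the second it is the integral Bockstein of that projection. In particular $n\le e$. Let $x\in H_{n-1}\Omega Y$ be the image of the top class of $M$. It is primitive, and it pairs nontrivially with the cohomology suspension of $u$.

*Suppose $n=2a$ is even.* The map $\Omega S^{n+1}\to K(\mathbb Z_{(p)},n)$ is $(n+2p-3)$-connected. So $u$ lifts to the $e$-skeleton $J$ of $\Omega S^{n+1}$, which has only even cells. The odd homotopy groups of $BU(a)$ vanish $p$-locally below degree $2p$. Hence a generator $S^{2a}\to BU(a)$ extends over $J$. Its top Chern class is $\pm(a-1)!$, a unit.

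Let $Y'\to Y$ be the sphere bundle pulled back from $BU(a)$. Its Euler class is a unit multiple of $u$. The space $Y'$ is simply connected; when $n=2$ this uses that $u$ is nonzero mod $p$. The Gysin sequence gives the bound on its dimension.

The connecting map $\Omega Y\to S^{n-1}$ is nonzero on $x$, so it is onto in homology. The Serre spectral sequence of the principal fibration $\Omega Y'\to\Omega Y\to S^{n-1}$ therefore collapses. This gives the injectivity in (3), and comparison of Poincaré series gives the count of generators.

*Suppose $n$ is odd.* The map $S^n\to K(\mathbb Z_{(p)},n)$ is $(n+2p-3)$-connected, so $u$ lifts to a map $Y\to S^n$. Let $Y'$ be its fiber, which is simply connected. Write $H_*\Omega S^n=k[\tau]$, with $\tau$ the image of $x$. The map $H_*\Omega Y\to k[\tau]$ is onto, so (3) follows as before once we know that $\dim Y'\le e$.

We claim that $\tau$ acts locally nilpotently on $H_*Y'$. The space $Y'$ is the two-sided bar construction $B(\ast,\Omega Y,\Omega S^n)$. So there is a spectral sequence of right $k[\tau]$-modules
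$$\operatorname{Tor}^{H_*\Omega Y}(k,k[\tau])\Longrightarrow H_*Y'.$$
On the bar complex, consider the operator that applies $\operatorname{ad}x$ as a derivation to the factors $H_*\Omega Y$ and adds the action of $x$ on $k[\tau]$. It is null homotopic, by the usual homotopy that inserts $x$ in every position. So $\tau$ acts on $\operatorname{Tor}$ as $-\operatorname{ad}x$.

The class $x$ is a primitive of even degree less than $2D$ in $H_*\Omega Y\subset H_*\Omega X$. By Hypothesis 6.2, $\operatorname{ad}x$ is locally nilpotent. The filtration of $H_*Y'$ is increasing, bounded below and exhaustive, so the claim follows.

The Wang sequence shows that $\tau:H_jY'\to H_{j+n-1}Y'$ is injective when $j+n>e$. Together with the claim, this gives $H_jY'=0$ for $j>e-n$. ∎

**Proposition 6.5.** *Repeated application of Lemma 6.4, starting from $X$, reaches a contractible space after finitely many steps. Every space that occurs has dimension at most $D$.*

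*Proof.* Call a step *odd* or *even* according to the parity of $n$. By Theorem 2.5 and Lemma 5.2(3), $X$ has at most $c$ odd generators of degree at most $2D$. No step creates generators. So as long as dimensions remain at most $D$, there are at most $c$ odd steps. By Lemma 5.3, each space reached also has at most $c$ even generators that are cocycles.

Let $Y$ be a noncontractible space that has been reached, of dimension $e\le D$. Its lowest generator is a cocycle of degree at most $e$. If that generator is even, Lemma 5.3 applies to it. In either case $Y$ has an odd generator of degree less than $2D$. Let $b$ be the lowest degree of an odd generator. The even steps before the next odd step leave $b$ unchanged, and they fall into two stages.

- *While $m<b$*, each even step removes an even generator of degree less than $b$. These generators are cocycles, since there are no decomposables of odd degree at most $b$. So there are at most $c$ of them, and their degrees are at most the dimension at the start of the stage.
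- *Once $m=b$*, each even step removes a generator of degree $b+1$. These generators are cocycles, since decomposables now begin in degree $2b>b+2$. The same two bounds apply.

Each stage therefore ends, and it multiplies the dimension by at most $c+1$. Odd steps do not raise the dimension. After $c$ odd steps no odd generator of degree less than $2D$ remains, so the space is then contractible.

By induction on the number of steps, all dimensions are at most
$$(c+1)^{2c}\,d\le d^{d+1}=D.$$
So the bounds used above remain valid throughout. ∎

## 6.4 Proof Of Theorem 6.1

Lemma 5.1 and Proposition 6.3 show that (a) implies Hypothesis 6.2. So does (c), trivially.

Assume Hypothesis 6.2. Proposition 6.5 gives (e). In each of its fibrations, the dimensions of the base and the fiber add up to at most $2D<2p-3$. So these fibrations are unipotent, by Lemma 3.8. Starting from the contractible space and working back to $X$, Theorem 2.2 and Proposition 3.7 give (b). Clearly (b) implies (a).

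Next, (e) implies (d). For each $i$ there is a fibration with total space $\Omega X_i$ and fiber $\Omega X_{i+1}$, whose base is an odd sphere or the loop space of one. The Serre spectral sequence shows that polynomial growth passes from fiber to total space.

It remains to show that (d) implies (c). Write $H_*\Omega X=U\mathfrak g$. Polynomial growth forces the even part of $\mathfrak g$ to be finite dimensional. So for large $n$ the ideal $\mathfrak g_{\ge n}$ lies in odd degrees, and its enveloping algebra is an exterior algebra $\Lambda$.

Suppose $\Lambda$ has infinitely many generators. Then $\Lambda^\sharp$ is free over the subalgebra on any finite set of them, so $\operatorname{Tor}_s^\Lambda(k,\Lambda^\sharp)=0$ for $s>0$. The group $\operatorname{Tor}_0$ also vanishes, because $\Lambda$ has no socle. So $\Lambda$ has infinite depth, contrary to Lemma 5.2(1) and Theorem 2.5.

Thus $\mathfrak g$ is finite dimensional. The primitives of $U\mathfrak g$ are spanned by $\mathfrak g$ and the iterated $p^{\text{th}}$ powers of its even elements. The bracket of two primitives therefore lies in $\mathfrak g$, and long brackets vanish for degree reasons. ∎

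# Chapter 7. Consequences And Complements

Recall that a simply connected finite complex $X$ is *rationally elliptic* if $\pi_*X\otimes\mathbb Q$ is finite dimensional. Otherwise the partial sums of the ranks of its homotopy groups grow exponentially [FHT2, §33].

## 7.1 Almost All Primes

**Corollary 7.1.** *Let $X$ be a simply connected finite complex of dimension $d\ge2$. If $X$ is rationally elliptic, then for all but finitely many $p$, both periodic towers converge at $X$ at every height. If it is not, then for every $p>2d^{d+1}$, both towers diverge at every height.*

*Proof.* If $X$ is rationally elliptic, then for all but finitely many $p$ the space $\Omega X_{(p)}$ is a finite product of odd spheres and their loop spaces [MW]. So condition (d) holds. Otherwise the rational Betti numbers of $\Omega X$ have no polynomial bound, and (d) fails at every prime. ∎

**Example 7.2.** If $X$ is a suspension, $H_*\Omega X$ is a tensor algebra. So for $p>2d^{d+1}$ the periodic towers converge at $X$ exactly when $\widetilde H_*X$ has dimension at most one. In particular, they diverge at mod $p^r$ Moore spaces at every height in this range of primes.

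## 7.2 Height One At Every Prime

For $h=1$ the two towers agree, by the telescope theorem of Mahowald and Miller. In this case the divergence in Corollary 7.1 needs no restriction on $p$.

**Theorem 7.3.** *Let $X$ be a simply connected finite complex. If the $v_1$-periodic tower converges at $X$ for some prime $p$, then $X$ is rationally elliptic.*

*Proof.* Take $V$ to be a mod $p$ Moore space with its Adams map $v$. Each spectrum $(\partial_n\wedge X^{\wedge n})_{h\Sigma_n}$ has finite dimensional $K(1)$-homology [Ra]. So each $\Phi P_nX$ has finite homotopy groups [HS, §8]. By Corollary 3.2 and periodicity, the groups $\pi_j\Phi X$ have bounded order.

Let $C$ be the suspension of the cofiber of $v$, a complex of type $2$. Let $Y$ be the $C$-nullification of the simply connected cover of $\Omega X_{(p)}$. Nullification at $C$ does not change $v_1$-periodic homotopy [Bo, 4.6]. Since $Y$ is $C$-null, its mod $p$ homotopy groups agree with its $v_1$-periodic ones in large degrees. Hence the groups $\pi_m(Y)/p$ have bounded order for large $m$.

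Let $r$ be the rank of $\pi_m\Omega X$, and take $n>m$. The rational Hurewicz map of a loop space is injective. So by Lemma 4.1, $\pi_m\Omega X\otimes\mathbb Q$ embeds in $H_m(Q_n;\mathbb Q)$. Since $Q_n$ is finite, there is a map $Q_n\to\bigvee^rS^m$ for which the composite $\pi_m\Omega X\to\mathbb Z_{(p)}^r$ is a rational isomorphism.

The space $\Omega^\infty L_{K(1)}\bigvee^rS^m$ is $C$-null. So this composite extends to a homomorphism
$$\pi_mY\to\big(\pi_0L_{K(1)}S/\text{torsion}\big)^r=\mathbb Z_p^r.$$
The closure of its image is a lattice of rank $r$, and hence $\pi_mY$ maps onto $(\mathbb Z/p)^r$. The ranks $r$ are therefore bounded, which rules out exponential growth. ∎
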